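# The bridge number of every link is computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that computes the bridge number of every knot and link in $S^3$. More generally, it computes the genus $g$ bridge number of every link in every closed orientable 3-manifold. The earlier algorithms of Bachman and Coward apply to hyperbolic knots.

## 1. Introduction

Let $L$ be a link in a closed connected orientable 3-manifold $M$. A *$(g,b)$-splitting* of $L$ is a genus $g$ Heegaard surface such that $L$ meets each handlebody in $b$ simultaneously boundary-parallel arcs. Let $b_g(L)$ be the least such $b$. In $S^3$, the number $b_0(L)$ is the classical bridge number.

**Previous results.** Bachman [Ba] gave an algorithm for the bridge number of a hyperbolic knot in $S^3$ whose thin position is a bridge position. He proved a similar conditional result in non-Haken manifolds. Coward [Co] removed the condition in $S^3$, showing that $b_0$ is computable for all hyperbolic knots. This is the best result known to us. Both authors use hyperbolicity to control normal tori.

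For satellite knots, Schubert [Sb] proved a lower bound and a formula for connected sums, and Taylor and Tomova [TT] studied the genus one analogue of the bound. These results do not determine the bridge number in general.

**Theorem 1.** *There is an algorithm which, given a triangulated closed connected orientable 3-manifold $M$, a link $L$ in its 1-skeleton, and integers $g\ge0$ and $b\ge1$, decides whether $L$ has a $(g,b)$-splitting. Consequently $b_g(L)$ is computable. In particular, the bridge number of every knot and link in $S^3$ is computable.*

This removes hyperbolicity and allows any number of components, any ambient manifold and any genus. To our knowledge it is new already for knots in $S^3$ with $g=0$. We give no bound on the running time.

Our main tool works in any triangulation, whatever normal spheres and tori it contains. Write $M|F$ for $M$ cut along $F$. Call closed two-sided surfaces $F,F'\subset\operatorname{int}M$ *cut-equivalent* if some homeomorphism $M|F\to M|F'$ is the identity on $\partial M$ and takes the two copies of each component of $F$ to the two copies of a component of $F'$.

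**Theorem 2.** *Given a triangulated compact orientable 3-manifold and an integer $n$, one can compute a finite list of surfaces with the following property. Every closed two-sided normal or almost normal surface with at most $n$ components, each of genus at most $n$, is cut-equivalent to a member of the list.*

Now let $M$ be compact, connected and orientable, with no boundary spheres, and fix a partition $\partial M=\partial_-M\sqcup\partial_+M$. Let $g(M)$ be the least genus of a Heegaard splitting inducing this partition.

**Theorem 3.** *The number $g(M)$ is computable.*

We claim no priority for computing Heegaard genus: see Johannson [Jo] for Haken manifolds, Lackenby [La] for simple manifolds with boundary, and Li [Li] for closed atoroidal manifolds. We need a prescribed partition in the presence of essential annuli and tori, so we derive this version from Theorem 2.

Section 3 reduces Theorem 1 to Theorem 3. Section 4 proves a theorem about word equations, from which Sections 5 and 6 deduce Theorems 2 and 3.

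**Sources of ideas.** Word equations were applied to normal curves in [SSS], and interval pairings to normal surfaces in [AHT]. The dichotomy between bounded complexity and periodicity comes from Makanin [Mak]. Passing to a limit in order to shorten follows Rips and Sela [RS], and shrinking the domains of pairings follows [GLP].

## 2. Background

Manifolds are compact and orientable, and triangulations are simplicial. A closed *almost normal* surface consists of normal discs and one exceptional piece. That piece is an octagon, or two normal discs joined by an unknotted tube.

A *cobordism* is a 3-manifold $X$ with $\partial X=R_-\cup\gamma\cup R_+$. Here $\gamma$ is a possibly empty union of annuli, called *sutures*, each joining $\partial R_-$ to $\partial R_+$. Build $X$ from $R_-\times I$ by attaching handles away from $\gamma$, with $n_i$ handles of index $i$. Let $h(X)$ be the least value of $n_1-n_0$; compare [Go].

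If $X$ is connected and $R_-\neq\emptyset$, then $n_1-n_0\ge0$. When there are no sutures, reordering the handles gives
$$h(M)=g(M)-1+\tfrac12\chi(\partial_-M).\tag{1}$$

A *generalized splitting* of $M$ consists of a closed two-sided surface $F$ without sphere components, and Heegaard splittings $V_j\cup_{H_j}W_j$ of the components $M_1,\dots,M_s$ of $M|F$. We require that $\partial_-M\subset\bigcup V_j$, that $\partial_+M\subset\bigcup W_j$, and that each component of $F$ lies between some $W_i$ and some $V_j$ with $i<j$. Its *cost* is
$$\sum_j\tfrac12\big(\chi(\partial_-V_j)-\chi(H_j)\big).$$
This is $n_1-n_0$ for an associated handle decomposition, so it is at least $h(M)$.

The *levels* of the splitting are $T_0=\partial_-M$ and, for $1\le j\le s$, the surfaces
$$(T_{j-1}\setminus\partial_-V_j)\cup H_j,\qquad T_j=(T_{j-1}\setminus\partial_-V_j)\cup\partial_-W_j.$$
Each level $E$ is homologous to $\partial_-M$ and satisfies
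$$\chi(E)\ge\chi(\partial_-M)-2\cdot\text{cost}.\tag{2}$$

We use the following known results.

**(F1)** The genus $g(M)$ is additive under connected sum and boundary connected sum. It increases by one when a 1-handle is attached with both feet on $\partial_-M$ or both on $\partial_+M$. These are consequences of Haken's lemma for spheres and discs [CG, Sc].

**(F2)** ([ST]; see [La, Theorem 3.4].) Let $M$ be irreducible with incompressible boundary. Suppose it is neither $S^3$ nor a product with ends $\partial_\pm M$. Then $M$ has a generalized splitting of cost $h(M)$ in which $F$ is incompressible and each $H_j$ is *strongly irreducible*. This means that $H_j$ compresses to both sides in $M_j$, and any two compressing discs on opposite sides meet. (Trivially split product pieces have been deleted.)

By (1) and (2), each $H_j$ in such a splitting has genus at most $g(M)$. If $F\cup\partial M\ne\emptyset$, each $H_j$ has genus at least two and each term of the cost is positive. In that case $s\le h(M)$.

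**(F3)** ([Su, Lemma 1.11].) The surfaces $F$ and $H_j$ in (F2) can be isotoped to meet a given properly embedded incompressible surface only in curves essential in both.

**(F4)** Let $M\neq S^3$ be triangulated and irreducible, with incompressible boundary and no boundary spheres. A closed incompressible surface without sphere components is isotopic to a normal surface [Mat]. A strongly irreducible Heegaard surface is isotopic to an almost normal surface (Rubinstein and Stocking; see [BDS, Theorem 1.1]).

**(F5)** There are algorithms for prime decomposition, for maximal compression of the boundary, and for recognizing $S^3$ and compression bodies [JT, Mat].

We also use three combinatorial results. Presburger arithmetic, the first-order theory of $(\mathbb Z,+,<)$, is decidable. Every infinite sequence in $\mathbb N^r$ has terms $m_i\le m_j$ with $i<j$ (Dickson's lemma). A word of length at least $p+q$ with periods $p$ and $q$ has period $\gcd(p,q)$ (Fine and Wilf [FW]).

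## 3. From bridge number to Heegaard genus

Choose positive integers $b_i$ with sum $b$, one for each component of $L$. Make the exterior $X$ of $L$ a cobordism by placing $2b_i$ meridional sutures on the $i$th boundary torus. The complementary annuli lie alternately in $R_-$ and $R_+$. Put $k=g+b-1$.

A genus $g$ handlebody with $b$ trivial arcs consists of $b$ balls, each containing one trivial arc, joined by $k$ one-handles. Conversely, in a handle decomposition of $X$ we may cancel the 0- and 3-handles, add cancelling pairs of 1- and 2-handles, and put the 1-handles first. Therefore
$$L\text{ has a }(g,b)\text{-splitting with }b_i\text{ bridges on component }i\iff h(X)\le k.\tag{3}$$

Put $c=2k(2k+1)$. For each suture $\sigma$, build a surface $Q_\sigma$ with one boundary circle, the *root*, as follows. Take a rooted binary tree of pairs of pants with $c+1$ generations, and cap its outer circles with once-punctured tori. Call these pants and tori *pieces*.

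Let $Q=\bigsqcup Q_\sigma$, and form
$$Y=X\cup_{\gamma=\partial Q\times I}(Q\times I),\qquad \partial_-Y=R_-\cup(Q\times0),\qquad\partial_+Y=R_+\cup(Q\times1).$$

**Proposition 4.** *We have $h(X)\le k$ if and only if $h(Y)\le k$.*

*Proof.* A handle decomposition of $X$ extends over $Q\times I$ with no new handles, so $h(Y)\le h(X)$. We assume $h(Y)\le k$ and prove $h(X)\le h(Y)$.

**Main case: $X$ is irreducible and its meridians are incompressible.** Innermost disc and outermost arc arguments along $\gamma$ show that $Y$ is irreducible with incompressible boundary. They also show that the vertical annuli over the boundaries of the pieces are incompressible.

If $Y$ is a product, then $\gamma$ is isotopic to a union of vertical annuli [Wa, Lemma 3.4], so $h(X)=0$. Otherwise take a splitting as in (F2), and apply (F3) to the vertical annuli. There are at most $2k+1$ levels. Cutting a level along the annuli produces no discs or spheres.

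For a level $E$ and a piece $P$, put
$$e(E,P)=\chi(P)-\chi\big(E\cap(P\times I)\big).$$
Since $E$ is homologous to $\partial_-Y$, some component $C$ of $E\cap(P\times I)$ projects to $P$ with nonzero degree. Thus $C$ has boundary, and the image of $\pi_1C$ has finite index in $\pi_1P$. Comparing ranks of free groups gives $\chi(C)\le\chi(P)$, with equality only if $\pi_1C\to\pi_1P$ is an isomorphism. Hence $e(E,P)\ge0$.

We have $\chi(E\cap X)\le0$ and $\chi(\partial_-Y)=\chi(Q)$, so (2) gives $\sum_Pe(E,P)\le2k$. Call $P$ *good* if $e(E,P)=0$ for every level $E$. At most $c$ pieces are not good.

Let $P$ be good. Each level meets $P\times I$ in one component carrying $\pi_1P$, together with components of Euler characteristic zero. None of the latter is a torus, because the $H_j$ have genus at least two and a handlebody contains no incompressible torus. So they are incompressible annuli.

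By [Wa, Proposition 3.1 and Corollary 3.2], each of these components is a horizontal copy of $P$ or an annulus parallel into $\partial P\times I$. Push the annuli into a collar of $\partial P\times I$. Just beyond the collar there is then a vertical annulus $B_P$, parallel to the root-side boundary of $P$, which meets *each level in exactly one circle*.

On every path from a root to a leaf, take the first good pair of pants $P$. It exists because there are $c+1$ generations. Let $B$ be the union of the corresponding annuli $B_P$.

Each of $H_j$, $\partial_-V_j$ and $\partial_-W_j$ lies in a single level. Hence $B$ meets each compression body in incompressible annuli running from its negative to its positive boundary. Choose a complete system of compressing discs disjoint from these annuli. In the product obtained by cutting along the discs, the annuli can be made vertical. Thus $Y$ has a handle decomposition with $n_1-n_0=h(Y)$ in which $B$ is vertical and misses the handles.

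Every component of $Y|B$ meets $\partial_-Y$, so it contributes a nonnegative amount to $n_1-n_0$. The component $X'$ containing $X$ therefore has $h(X')\le h(Y)$.

Now $X'$ is $X$ with a product $Q'_\sigma\times I$ attached at each suture, and each $Q'_\sigma$ is *planar*. Attach copies of $D^2\times I$ to turn each $Q'_\sigma$ into an annulus. This adds no handles, and the resulting cobordism is homeomorphic to $X$. So $h(X)\le h(Y)$.

**The other irreducible case.** If $X$ is irreducible and a meridian compresses, then $X$ is a solid torus and $L$ is $S^1\times\{\mathrm{pt}\}\subset S^1\times S^2$. This knot has a $(1,b)$-splitting, so $h(X)\le b$. The manifold $Y$ consists of $2b$ products over closed surfaces, joined in a cycle by 1-handles. By (F1), $g(Y)=1+\sum\operatorname{genus}(Q_\sigma)$. By (1), $h(Y)=b$.

**General case.** Take a prime decomposition $X=\#X_i$. Then $Y=\#Y_i$, where $Y_i$ is $X_i$ with the relevant products attached, and $Y_i=X_i$ if $X_i$ is closed. By (F1) and (1),
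$$h(Y)+1=\sum_i(h(Y_i)+1).$$
The summands are nonnegative, so each $h(Y_i)\le k$. The preceding cases give $h(X_i)\le h(Y_i)$. Taking the connected sum of splitting surfaces gives $h(X)+1\le\sum(h(X_i)+1)\le h(Y)+1$. ∎

## 4. Orbits of word equations

### 4.1 Statement

A *system* consists of:

- finitely many variables $x$, each with a formal reverse $\bar x$ and a weight $\kappa(x)\in\mathbb Z$;
- finitely many equations between words in the letters $x,\bar x$;
- finitely many labels, each assigned to a letter.

A *solution* $w$ assigns integer lengths $w(x)=w(\bar x)\ge0$ so that labelled letters have length 1 and the two sides of each equation have equal length. Its *length* is $N=\sum_xw(x)$.

Regard $x$ as a row of $w(x)$ unit *cells*. An *oriented cell* is a cell with a direction, and it has weight $\kappa(x)$. Each equation matches the oriented cells of its two sides. These matchings are the edges of a multigraph, whose components we call *orbits*. For a set $X$ of vertices of a graph, $\partial X$ denotes the set of edges with exactly one end in $X$.

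Each label marks the two orientations of its cell. The *type* of $w$ records which marked oriented cells share an orbit, and the total weight of each orbit containing one. We call $w$:

- *full* if every orbit contains a marked oriented cell;
- *minimal* if no shorter solution has the same type;
- *$\beta$-tame* if $|\kappa(X)|\le\beta(1+|\partial X|)$ for every set $X$ of oriented cells.

A minimal solution is full, since the cells underlying an unmarked orbit can be deleted.

**Theorem 5.** *Given a system and an integer $\beta$, one can compute a finite list of full solutions with the following property. If a type is realized, and all full solutions of that type are $\beta$-tame, then the list contains a solution of that type.*

First we put the system in interval form. For each equation, introduce a new variable of weight zero for each occurrence of a letter, equate it to that letter, and rewrite the equation in the new variables. This subdivides the edges of the multigraph, so it preserves types, fullness and $\beta$-tameness.

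We can now lay the variables end to end along $[0,N]$, with *breakpoints* $0=a_0\le a_1\le\cdots\le N$, so that each equation is a *pairing*. This is an isometry $f:[a_i,a_j]\to[a_{i'},a_{j'}]$, possibly reversing orientation. Let $n$ bound the numbers of breakpoints and pairings.

It suffices to compute a bound on the length of minimal $\beta$-tame solutions. A *certificate* is a Presburger formula in $w$ that no minimal $\beta$-tame solution satisfies. We describe an effectively enumerable family $\Phi_1,\Phi_2,\dots$ of certificates, and prove:

$(*)$ *For some $B$, every solution of length greater than $B$ satisfies one of $\Phi_1,\dots,\Phi_B$.*

For each $B$ this is a Presburger sentence. We can therefore find $B$ by testing $B=1,2,\dots$, which proves Theorem 5.

### 4.2 The certificates

**Refinements.** A set $S$ of integer points containing the breakpoints cuts $[0,N]$ into *blocks*. A point $y\in S$ is *matched* for a pairing $f$ if $f(y)\in S$. Splitting equations at some matched points gives a *refinement*. This is a system whose variables are the blocks, with inherited weights and labels. Each of its solutions gives a solution of the original system with the same length and type.

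The *shape* of a refinement records which blocks make up each variable and where the equations are split. There are finitely many shapes for each value of $|S|$. The statement that $w$ has a refinement of a given shape is a Presburger formula.

Call an equation *trivial* if each side is a single letter. The trivial equations partition the blocks into classes. Using a spanning tree in each class, replace all its blocks by one representative $x$ or its reverse. Give $x$ the sum of their weights, and let $m(x)$ be their number. After discarding tautologies and repetitions, the remaining trivial equations have the form $x=\bar x$.

The result is the *reduced system*. A solution $v$ of it lifts to a solution of the original system with the same type and with length $\sum m(x)v(x)$. A class is *free* if it is unlabelled and occurs in no nontrivial equation.

The first three families of certificates are as follows.

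**(C1)** For a given $k$: some set $X$, consisting of at most $k$ runs of consecutive equally oriented cells, violates $\beta$-tameness. This is a Presburger condition, since $\kappa(X)$ and $|\partial X|$ are piecewise linear in the endpoints and breakpoints.

**(C2)** For a given shape with a free class: $w$ has a refinement of this shape. Such a $w$ is not full.

**(C3)** For two given shapes whose reduced systems are isomorphic, including weights and labels, and whose multiplicities satisfy $m\le m'$ and $m\ne m'$: $w$ has refinements of both shapes. Such a $w$ is not minimal. Indeed, it is the lift of a positive solution $v'$ of the second reduced system. Lifting $v'$ through the first gives a shorter solution of the same type.

The fourth family handles periodicity. A *chain* is a finite sequence of pairings and their inverses. Its composite has the form $y\mapsto\pm y+\ell(a)$. The sign and the integer linear form $\ell$ in the breakpoints depend only on the chain. A chain is *defined on* an interval if the successive images lie in the successive domains. A positive integer $p$ is a *$k$-period* of an interval if some chain of length at most $k$ is defined on it and acts as $y\mapsto y+p$.

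**(C4)** The data are a shape, a set $A$ of blocks, an integer vector $\psi$ supported on $A$, a vector $d\in\mathbb Z^r$, and an integer $k\ge1$. We require that:

- $A$ is connected under the relation of occurring in a common refined equation;
- $\psi$ has equal totals on the two sides of each refined equation;
- $\sum\psi(x)>0$ and $\sum\kappa(x)\psi(x)=0$.

The *active intervals* are the blocks in $A$ and both sides of every refined equation involving $A$. The formula says that $w$ has a refinement of this shape, and that there are positive integers $\tau,p_1,\dots,p_r$ satisfying the following conditions. Here $w_u=w-u\psi$ and $q_j=p_j-ud_j$.

(a) For every integer $0\le u\le N/k$, each block of $A$ has length at least $3\tau$ in $w_u$, and $1\le q_j\le\tau$ for all $j$.

(b) For the same $u$, call a run of $3\tau$ cells in an active interval of $w_u$ a *window*. Every window has some $q_j$ as a $k$-period, and every $q_j$ is a $k$-period of some window.

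(c) We have $\gcd(p)\le N/\Lambda$, where $\Lambda=4^{15}k^2(1+\|d\|_\infty)$. If $d\ne0$, then $p$ is not proportional to $d$.

These are Presburger conditions. In particular, since $p_j\le N$, the gcd condition fails exactly when there is an integer $D>N/\Lambda$ with every $p_j\in\{D,2D,\dots,\Lambda D\}$.

**Lemma 6.** *A solution satisfying (C4) is not minimal.*

*Proof.* Put $D=\gcd(p)$. We first find $u=eD$ with $e\ge1$, $u\le N/k$ and $\gcd(p-ud)=D$. If $d=0$, take $e=1$.

Otherwise let $\Delta$ be a nonzero $2\times2$ minor of the pair of vectors $p/D,d$. Then $|\Delta|\le2\|d\|_\infty N/D$. Any prime dividing all entries of $p/D-ed$ divides $\Delta$. Since $p/D$ is primitive, each such prime rules out at most one residue class of $e$.

If $\Delta$ has $s$ distinct prime factors, inclusion and exclusion leaves at least $2^{-s}E-2^s$ values of $e$ in $\{1,\dots,E\}$. So some $e\le4^s+1$ works. Only six primes are smaller than 16, whence $4^s\le4^6|\Delta|^{1/2}$. Therefore
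$$u\le4^7\big(2\|d\|_\infty ND\big)^{1/2}\le N/k.$$

The solution $w_u$ is shorter than $w$. We show that it has the same type.

A *colouring* is a function on oriented cells that is constant on orbits. It assigns to each interval a word whose letters are pairs of colours. Take any colouring of $w$ or of $w_u$.

By (b), every window has least period at most $\tau$. By Fine and Wilf, consecutive windows have the same least period. Since $A$ is connected, all windows have the same least period. By Fine and Wilf again, this period divides every $q_j$. So every active interval has period $D$.

Now change the word on each block of $A$ by inserting or deleting whole periods, so that it has the length required by the other solution. Both lengths are at least $D$. Each side of an equation involving $A$ remains $D$-periodic and keeps its first $D$ letters. The two sides have equal lengths, so they remain equal.

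This gives mutually inverse correspondences between colourings of $w$ and of $w_u$. They commute with merging colours, so they match the colourings by orbits. They also preserve the colours of marked cells, which lie outside $A$.

For a given colour, the number $z$ of its occurrences among the orientations of $D$ consecutive cells is the same throughout all active intervals. Its total weight therefore changes by $-z(u/D)\sum\kappa(x)\psi(x)=0$. Hence the types agree. ∎

### 4.3 Passing to a limit

Suppose $(*)$ fails. Choose solutions $w^\nu$ of lengths $N=N_\nu>\nu$ such that $w^\nu$ satisfies none of $\Phi_1,\dots,\Phi_\nu$.

Fix a nonprincipal ultrafilter on the indices $\nu$. Limits and the phrase "almost always" refer to it, and we suppress $\nu$. Each fixed certificate almost always fails. Any choice among finitely many possibilities is almost always constant.

Let $\Gamma$ be the multigraph on the integer points of $[0,N]$ with an edge from $y$ to $f(y)$ for each pairing $f$ defined at $y$.

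**Lemma 7.** *For each $C$, there are only finitely many integers $s$ such that $\Gamma$ almost always has a vertex set $S$ with $|S|=s$ and $|\partial S|\le C$.*

*Proof.* Suppose there are infinitely many. Add the breakpoints to each $S$, increasing $C$ by at most $2n^2$. Refine along $S$, splitting at all matched points. For each $s$ the shape is almost always constant.

A nontrivial equation with $j\ge1$ interior cut points has $j+2\le3j$ letters. Each of these points accounts for an edge of $\partial S$. So the nontrivial equations have at most $3C$ letters in total. By (C2) there is no free class, so the number of classes is bounded independently of $s$.

Let $X$ be the orbit of an oriented cell under the trivial equations alone. It has one oriented cell in every block of its class, or two in every block. Thus $|\partial X|\le6C$. By (C1), the weight of the class has absolute value at most $\beta(1+6C)$.

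So only finitely many reduced systems occur, and one of them occurs for infinitely many $s$. The totals $\sum m(x)$ tend to infinity with $s$. Dickson's lemma now gives a certificate (C3) that almost always holds, a contradiction. ∎

Put $\alpha_i=\lim a_i/N$. The rescaled pairings converge to *limit pairings* between subintervals of $[0,1]$. A chain is *defined with room* on a compact interval if its successive limit images lie in the interiors of the limit domains. This property persists under small changes of the breakpoints.

A *limit orbit* is an orbit of the limit pairings and their inverses, restricted to the interiors of their domains. Let $Z$ consist of the $\alpha_i$ together with all finite limit orbits containing some $\alpha_i$. This set is finite.

**Lemma 8.** *Let $K\subset[0,1]\setminus Z$ be compact. There is $t_0>0$ such that, for all $x\in K$ and $0<t\le t_0$, some chain is defined with room on $[x-t,x+t]$ and almost always acts as $y\mapsto y+p$ with $0<p\le tN/20$.*

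*Proof.* Consider a pair $(x,t)$, with $t$ small, for which no such chain exists. Call an edge from $y$ to $f(y)$ *deep* if $y$ is at distance at least $3tN$ from both ends of the domain of $f$. Let $J$ be the set of integers within $tN/40$ of $xN$. For $y\in J$, let $S(y)$ be its component in the graph of deep edges. Fix an integer $R>2(20/t+1)$.

Suppose two deep paths of length less than $R$ lead from $y$ to distinct points at distance at most $tN/20$, and their chains have the same sign. Follow one chain and then the inverse of the other. In the appropriate order, this gives a translation by some $p\in(0,tN/20]$, defined on $[(x-2t)N,(x+2t)N]$. There are finitely many chains of length less than $2R$. So our assumption implies that almost always no such pair of paths exists.

The pigeonhole principle now gives
$$|S(y)|<R,\qquad |S(y)\cap J|\le2.$$
Hence at least $tN/50$ components meet $J$. At most $7ntN$ edges are not deep, and each contributes to the boundary of at most two components. Consequently some $y\in J$ has $|\partial S(y)|\le700n$ in $\Gamma$.

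If the lemma fails, there are such pairs $(x_i,t_i)$ with $t_i\to0$ and $x_i\to x\in K$.

Suppose the limit orbit of $x$ is infinite. For any $r$, there are $r$ chains defined with room near $x$ and taking $x$ to distinct points. For large $i$, these almost always give deep paths from every $y\in J$ to $r$ distinct points. We obtain sets with $r\le|S|<R$ and $|\partial S|\le700n$. As $r$ is arbitrary, this contradicts Lemma 7.

Suppose instead that the limit orbit is finite. Since $x\notin Z$, it has positive distance from all the $\alpha_j$. Fix a large $i$. By induction along paths of length less than $R$, every point of $S(y)/N$ is almost always close to this orbit, and every edge at that point is deep. Thus $\partial S(y)=\emptyset$ for all $y\in J$. A union of $r$ such components has empty boundary and size between $r$ and $rR$. This again contradicts Lemma 7. ∎

### 4.4 Completion of the proof of Theorem 5

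We construct a certificate (C4) that almost always holds. This is the required contradiction.

**The refinement.** Call the components of $[0,1]\setminus Z$ *gaps*. Choose $\delta>0$ so that distinct points of $Z\cup\bigcup_ff^{\pm1}(Z)$ are more than $10\delta$ apart, where $f$ runs over the limit pairings. A *match* of $f$ is a point $z\in Z$ in its closed domain with $f(z)\in Z$. The ends of the domain are matches.

For consecutive matches $z<z'$, split the pairing at $\lfloor(z+\delta)N\rfloor$ and $\lfloor(z'-\delta)N\rfloor$, cutting also at the images of these points. Call the equation between the two points *central*. Cut also at the points $\lfloor(z\pm2\delta)N\rfloor$ lying in $[0,N]$, for $z\in Z$. The resulting shape is almost always constant.

Each gap $(z,z')$ contains one *central block*, with limit $[z+2\delta,z'-2\delta]$. Central blocks occur only in central equations.

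Let $A$ be a class of central blocks under the equivalence relation generated by occurring in a common equation. Let $U$ be the union of their gaps. For consecutive matches $z<z'$ of $f$, the interval $(z,z')$ and its image either both lie in $U$ or both miss $U$, up to finite sets. So the limit pairings preserve $U$ up to finite sets.

**The vector $\psi$.** For $x\in A$, let $\rho(x)$ be the length of its gap. Put $\rho=0$ on the other blocks. Then $\rho$ has equal totals on the two sides of every equation.

Let $X$ be the set of oriented cells lying in $NU$. Then
$$|\partial X|=o(N),\qquad\kappa(X)=2N\sum\kappa(x)\rho(x)+o(N).$$
By (C1), $\sum\kappa(x)\rho(x)=0$.

Choose a $\mathbb Q$-linear map $\theta$ from the rational span of $Z$ to $\mathbb Q$, with $\theta(Z)\subset\mathbb Z$ and $\theta(\sum\rho(x))>0$. Then $\psi=\theta\circ\rho$ has the properties required in (C4).

**The periods.** Apply Lemma 8 to the set $K$ of points of $U$ at distance at least $\delta/2$ from $Z$. We may assume $t_0<\delta/10$.

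Let $x_0$ be the midpoint of a gap in $U$. Take a chain from the lemma for each pair $(x_0,2^{-i}t_0)$. The limits $\pi_i$ of the rescaled translation lengths tend to zero. They lie in the finitely generated group spanned by the $\alpha_j$, whose rank one subgroups are cyclic.

So for some $i$, either $\pi_i\pi_{i+1}=0$ or $\pi_i/\pi_{i+1}$ is irrational. In both cases the gcd of the two translation lengths is $o(N)$. Keep these two chains, and put
$$t=2^{-i-1}t_0,\qquad\tau=\lfloor tN/8\rfloor.$$

In the limit of each active interval, choose a finite $t/10$-dense set. For each chosen point $x$ lying in $K$, take the chain for $(x,t)$.

If a chosen point $x$ is not in $K$, it lies in a side of a central equation, close to a point of $Z$ whose counterpart on the other side is not in $Z$. By the choice of $\delta$, the counterpart $x'$ of $x$ lies in $K$. Take the chain for $(x',t)$ and conjugate it by the pairing, inverting it if the pairing reverses orientation. This does not change its linear form.

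In either case we get a chain defined with room on $[x-t/2,x+t/2]$. Let $\ell_1,\dots,\ell_r$ be the linear forms of all these chains, including the two at $x_0$. Put
$$p_j=\ell_j(a),\qquad \lambda_j=\ell_j(\alpha),\qquad d_j=\theta(\lambda_j).$$
Almost always $0<p_j\le tN/10$, and $\gcd(p)=o(N)$.

**How the periods change.** Let $\mu(y)$ be the Lebesgue measure of $U\cap[0,y]$. Since $U$ is invariant, a limit chain $y\mapsto y+\ell(\alpha)$ satisfies
$$\mu(y+\ell(\alpha))=\mu(y)+\ell(\mu(\alpha))$$
wherever it is defined. Before any conjugation, each of our chains is defined at a point $y$ with $[y,y+\lambda_j]\subset U$. Therefore $\ell_j(\mu(\alpha))=\lambda_j$.

The breakpoints of $w_u$ are $a_i-u\,\theta(\mu(\alpha_i))$. So in $w_u$ the $j$th chain translates by exactly $q_j=p_j-ud_j$.

**Verification of (a)–(c).** Take $k$ large, and in particular larger than the lengths of the chains. For $u\le N/k$, all cut points move by $O(N/k)$.

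If $\lambda_j=0$, then $q_j=p_j$. Otherwise $q_j/N$ is close to $\lambda_j\in(0,t/10]$. The central blocks remain much longer than $3\tau$. Hence (a) holds.

A rescaled window has length at most $3t/8$. It therefore lies well inside $[x-t/2,x+t/2]$ for a chosen point $x$ nearest its midpoint. Conversely, each of these intervals contains a window, as does the one around $x_0$. The chains are defined with room, so (b) holds.

Finally, suppose $d\ne0$ and $p$ is almost always proportional to $d$. Then $p=O(\gcd(p))=o(N)$. All the $\lambda_j$ then vanish, forcing $d=0$, a contradiction. Together with $\gcd(p)=o(N)$, this gives (c).

So a fixed certificate almost always holds. This proves $(*)$ and Theorem 5. ∎

## 5. Proof of Theorem 2

A *pattern* specifies finitely many disjoint pieces in each tetrahedron, up to normal isotopy. They are normal discs, apart from at most one exceptional piece. Some of the normal discs are declared *repeatable*, and the other pieces are *fixed*. A surface *has the pattern* if it is obtained by replacing each repeatable disc by one or more parallel copies.

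Let $F$ be as in Theorem 2. Declare one piece in each component of $F$ to be fixed, choosing the exceptional piece where there is one. Each maximal run of remaining parallel discs gives one repeatable disc. The resulting pattern has bounded size, so it belongs to a computable finite set. It suffices to treat one pattern. We discard patterns that meet $\partial M$, or whose sets of arc types disagree across a face.

**The system.** Consider three kinds of rows of product regions.

| Row | Product regions | Weight |
|---|---|---|
| One per repeatable disc | Prisms between consecutive copies | $+1$ |
| One per arc type occurring in a face | Rectangles between consecutive arcs | $-1$ |
| One per edge that is met | Segments between consecutive points | $+1$ |

Introduce a variable for each row. Its length is the number of regions in the row.

Seen from an adjacent tetrahedron, a row of rectangles is a concatenation of rows of prisms and of single rectangles lying between different boundary curves of the pattern. Seen from an adjacent face, a row of segments is one row of rectangles, or two such rows separated by a single segment.

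Write these descriptions as equations, using a new labelled variable of weight zero for each single rectangle or segment. The solutions correspond exactly to the closed surfaces having the pattern.

**The type determines the cut manifold.** Thicken the simplices to a handle decomposition of $M$. The thickened product regions form an $I$-bundle $\mathcal B\subset M|F$ over a compact surface. Let $G$ be the closure of its complement.

The manifold $G$ and its annuli $G\cap\mathcal B$ depend only on the pattern. Moreover $G$ contains $\partial M$ and both sides of each fixed piece. Each label lies on a definite annulus of $G\cap\mathcal B$, and every such annulus carries a label.

An oriented cell specifies a horizontal end of a product region. So orbits correspond to components of the horizontal boundary of $\mathcal B$. The weight of an orbit counts vertices minus edges plus faces, and is the Euler characteristic of that component.

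A solution is full exactly when every component of $\mathcal B$ meets $G$. This holds for $F$, since each of its components contains a fixed piece.

For a full solution, the type therefore determines the following for each component of $\mathcal B$:

- the annuli of $G$ to which it is attached;
- the Euler characteristic of its base;
- whether the base is orientable, which happens exactly when the horizontal boundary is disconnected;
- in the orientable case, which boundary circles of the annuli lie on the same horizontal side.

Let $F'$ come from a full solution of the same type as $F$. Corresponding bases are homeomorphic. If a base is orientable, orient it using the orientation of $M$ and a choice of horizontal side. By the last item, corresponding bases then induce the same orientations on their boundaries.

By the classification of surfaces, the identity on the boundary extends to a homeomorphism of the bases, in both the orientable and nonorientable cases. Lift it to an orientation-preserving homeomorphism of the $I$-bundles. On each annulus the lift covers the identity and preserves orientation, so we may take it to be the identity there.

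We obtain a homeomorphism $M|F\to M|F'$ that is the identity on $G$. The two sides of the fixed pieces determine which boundary components are paired. Hence $F'$ is two-sided and cut-equivalent to $F$.

**Tameness.** Let $F'$ be as above, and let $\widetilde F$ consist of its two copies in $M|F'$. Let $X$ be a set of oriented cells. Discard the boundedly many labelled ones, and regard the rest as vertices, arcs and discs of $\widetilde F$.

Call a vertex *mixed* if the cells containing it, including the vertex itself, are neither all in $X$ nor all outside $X$. At a mixed vertex there are incident cells of consecutive dimensions, exactly one of which is in $X$. Such an incidence is recorded by an edge of $\partial X$ or by a label. So there are $O(1+|\partial X|)$ mixed vertices. Here and below the constants are computable from the triangulation and the pattern.

Every cell added in passing to the closure $\overline X$ is incident to a mixed vertex. Every boundary circle of a regular neighbourhood of $\overline X$ passes next to one. Thus
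$$\kappa(X)=\chi(\overline X)+O(1+|\partial X|),$$
and the neighbourhood has $r=O(1+|\partial X|)$ boundary circles.

Since $\widetilde F$ has at most $2n$ components, each of genus at most $n$, we have $|\chi(\overline X)|\le r+4n(n+1)$. So all full solutions with the type of $F$ are $\beta$-tame, for a computable $\beta$.

Apply Theorem 5 to each pattern and keep the two-sided surfaces. This gives the required list. ∎

## 6. Proofs of Theorems 3 and 1

*Proof of Theorem 3.* By (F1) and (F5), we may assume that $M$ is irreducible with incompressible boundary. We can recognize $S^3$ and products with ends $\partial_\pm M$, whose genera are known. So assume that (F2) applies.

For $n=1,2,\dots$, run the following finite test.

1. Apply Theorem 2 to $M$ with bound $n^2$, and add the empty surface to the list.
2. For each listed surface $F'$, triangulate the components of $M|F'$. Apply Theorem 2 to each component with bound $n$.
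3. For each choice of one listed surface in every component, check by (F5) whether some ordering and choice of sides gives a generalized splitting of cost at most $n-1+\chi(\partial_-M)/2$.

If the test succeeds, then $g(M)\le n$ by (1). We show that it succeeds for $n=g(M)$.

Take the splitting from (F2). Every $H_j$ has genus at most $n$. If $F\neq\emptyset$, there are at most $h(M)<n$ pieces, and each $\partial_-V_j$ has total genus at most $n$. So $F$ has at most $n^2$ components, each of genus at most $n$.

By (F4) and Theorem 2, $F$ is cut-equivalent to a listed surface $F'$. The cut-equivalence carries the $H_j$ to strongly irreducible Heegaard surfaces of the components of $M|F'$. It respects $\partial M$ and the pairing of boundary components, so these surfaces form a generalized splitting of the same cost.

By (F4) and Theorem 2 again, each of them is cut-equivalent to a surface listed in step 2. That surface is a Heegaard surface of the same genus, inducing the same partition of the boundary. So the test succeeds.

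The first successful $n$ is therefore $g(M)$. ∎

*Proof of Theorem 1.* There are finitely many ways to write $b=\sum b_i$ with one positive term for each component of $L$. For each of them, construct a triangulation of the manifold $Y$ of Section 3. Compute $h(Y)$ using Theorem 3 and (1). By (3) and Proposition 4, $L$ has a $(g,b)$-splitting exactly when one of these manifolds satisfies $h(Y)\le g+b-1$.

If $g<g(M)$, there is no splitting of genus $g$. Otherwise one exists for some $b$, and testing $b=1,2,\dots$ computes $b_g(L)$. ∎
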